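\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
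\newcommand{\id}{\mathrm{id}}
\newcommand{\MI}{\mathsf{I}}

\title{On exact overlaps and dimension drop for analytic\\ self-conformal sets on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
B\'ar\'any, Kolossv\'ary, and Troscheit found a $\mathcal C^2$-open and dense set of analytic IFSs on
the line that are exponentially separated and therefore have no dimension drop. We determine all
analytic IFSs without dimension drop: they are the ones without exact overlaps. More generally,
unless the attractor is a point, the dimension of a self-conformal measure is the minimum of one and
the ratio of random walk entropy to Lyapunov exponent. This extends the recent solution of the exact
overlaps conjecture from self-similar to analytic systems. The main tool is an information
inequality for the conjugation of maps near the identity by random words. We also show that the open
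set above is dense in the analytic topology.
\end{abstract}

\section{Introduction and main results}

An iterated function system (IFS) on $I=[0,1]$ is a tuple $\Phi=(f_i)_{i\in\cI}$ of strict
contractions of $I$, indexed by $\cI=\{1,\dots,N\}$ with $N\ge2$. Together with a positive
probability vector $\bp=(p_i)_{i\in\cI}$, it determines a non-empty compact set $\Lambda$, the
attractor, and a probability measure $\mu_\bp$ through
\[
 \Lambda=\bigcup_{i\in\cI}f_i(\Lambda),\qquad \mu_\bp=\sum_{i\in\cI}p_i\,\mu_\bp\circ f_i^{-1},
\]
see \cite{Hutchinson}. For smooth maps with disjoint images, the dimensions of $\Lambda$ and
$\mu_\bp$ can be computed from the contraction rates. When the images overlap, the same formulas give
only upper bounds. They can fail to be attained when two different compositions of the maps
coincide. The exact overlaps conjecture, or dimension drop conjecture, asserts that below dimension
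one there is no other obstruction. It goes back to Simon \cite{Simon}.

Hochman \cite{Hochman} proved that a self-similar system has no dimension drop if distinct
compositions of length $n$ are at least exponentially far apart. The same was proved for M\"obius
systems by Hochman and Solomyak \cite{HS}, and for all analytic systems by Rapaport \cite{Rapaport}.
B\'ar\'any, Kolossv\'ary, and Troscheit \cite{BKT} introduced a dual IFS to verify this hypothesis,
and showed that it holds on a $\mathcal C^2$-open and dense set of analytic systems. K\"aenm\"aki
\cite{Kaenmaki} strengthened their conclusion to separation modulo M\"obius maps and extended the
method to higher dimensions. However, exponential separation is strictly stronger than the absence of
exact overlaps, as Baker \cite{Baker} and B\'ar\'any and K\"aenm\"aki \cite{BK} showed.

For self-similar systems the conjecture was recently settled by OpenAI \cite{OpenAI} and by Kittle
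and Kogler \cite{KK}; see \cite{RapaportDiag} for diagonal self-affine sets. Both proofs use that a
sum of many independent copies of the translation part of a random composition has small entropy.
As stressed in \cite{KK}, this depends on the commutativity of addition. To our knowledge the
conjecture has remained open for non-linear systems, even for M\"obius or quadratic maps.

In this article we prove the conjecture for all analytic systems on the line. We use \cite{OpenAI,KK}
only for systems conjugate to self-similar ones. For all other systems we give a different argument,
which exploits the failure of commutativity.

\subsection{Notation and main results}

Let $\mathfrak S_N$ be the space of IFSs $\Phi=(f_i)_{i\in\cI}$ whose maps $f_i\colon I\to I$ are real
analytic and satisfy $0<|f_i'|<1$ on $I$. Write $\Sigma_n=\cI^n$ and $\Sigma=\cI^{\mathbb N}$, and let
$\sigma$ be the left shift. For $u\in\Sigma_n$ put $f_u=f_{u_1}\circ\dots\circ f_{u_n}$. Logarithms
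are to base $2$, $H$ denotes Shannon entropy, and $\MI(\cdot\,;\cdot)$ denotes mutual information.

\begin{definition}
The IFS $\Phi$ has \emph{exact overlaps} if $f_u=f_v$ on $\Lambda$ for some distinct finite words
$u,v$. It satisfies the \emph{strong exponential separation condition} (SESC) if there is $c>0$ with
$\sup_I|f_u-f_v|\ge c^n$ for all $n$ and all distinct $u,v\in\Sigma_n$.
\end{definition}

The measure $\mu_\bp$ is exact dimensional by Feng and Hu \cite{FengHu}. Let
$\chi=-\sum_ip_i\int\log|f_i'|\,d\mu_\bp$ be its Lyapunov exponent. Let $s(\Phi)$ be the conformality
dimension, that is, the zero of
$t\mapsto\lim_n\frac1n\log\sum_{u\in\Sigma_n}\sup_I|f_u'|^t$. The standard upper bounds are
\begin{equation}\label{eq:upper}
 \dim_{\rm H}\Lambda\le\min\{1,s(\Phi)\}\quad\text{and}\quad
 \dim\mu_\bp\le\min\{1,H(\bp)/\chi\}\ \text{ for every }\bp.
\end{equation}
Let $\omega\in\Sigma$ have law $\bp^{\mathbb N}$, and regard
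$W_n=f_{\omega_1}\circ\dots\circ f_{\omega_n}$ as a random map on $I$. The \emph{random walk entropy}
is
\[
 h=h(\Phi,\bp)=\lim_{n\to\infty}\frac{H(W_n)}n=\inf_{n\ge1}\frac{H(W_n)}n .
\]
Our main result needs no separation hypothesis and allows exact overlaps.

\begin{theorem}\label{thm:main}
Let $\Phi\in\mathfrak S_N$ be such that $\Lambda$ is not a singleton. Then, for every positive
probability vector $\bp$,
\[
 \dim\mu_\bp=\min\{1,h/\chi\}.
\]
\end{theorem}

The hypothesis on $\Lambda$ is needed. The maps $x/8$ and $x/8+x^2/32$ have attractor $\{0\}$, and
they generate a free semigroup by \cite[Section~1.2.2]{BKT}.

By \cite[Corollary~1.7]{BKT}, the systems with equality in \eqref{eq:upper} contain an open and dense
set. We can now identify them exactly.

\begin{corollary}\label{cor:exact}
An IFS $\Phi\in\mathfrak S_N$ satisfies equality throughout \eqref{eq:upper} if and only if it has no
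exact overlaps.
\end{corollary}

Our second result concerns separation itself. For $\omega\in\Sigma$, the dual natural projection of
\cite{BKT} is
\begin{equation}\label{eq:dual}
 H_\omega=\sum_{n\ge1}\Big(\frac{f_{\omega_n}''}{f_{\omega_n}'}\circ
 f_{\omega_{n-1}\dots\omega_1}\Big)\cdot f_{\omega_{n-1}\dots\omega_1}'.
\end{equation}
Let $\mathfrak D_N$ be the set of $\Phi\in\mathfrak S_N$ such that $H_\omega\not\equiv H_{\tilde\omega}$
whenever $\omega_1\ne\tilde\omega_1$. By \cite[Section~2]{BKT}, this set is $\mathcal C^2$-open and its
members satisfy the SESC. The main theorem of \cite{BKT} is obtained by showing that it is
$\mathcal C^2$-dense. We show that its complement has arbitrarily large codimension in families of
polynomial perturbations.

\begin{theorem}\label{thm:dense}
Let $\Phi\in\mathfrak S_N$ satisfy $f_i(I)\subset(0,1)$ and $\sup_I|f_i'|<c<1$ for all $i$. For every
$k\ge1$ there are real polynomials $P_1,\dots,P_k$ and a cube $B\subset\bbR^{Nk}$ centred at $0$ such
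that $\Phi_t=(f_i+\sum_lt_{i,l}P_l)_{i\in\cI}$ lies in $\mathfrak S_N$ for $t\in B$, and
\[
 \overline{\dim}_{\rm B}\{t\in B:\Phi_t\notin\mathfrak D_N\}\le Nk-k+\frac{2\log N}{\log(1/c)} .
\]
Consequently, every member of $\mathfrak S_N$ is a limit of members of $\mathfrak D_N$, uniformly on a
complex neighbourhood of $I$.
\end{theorem}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, using Sections~\ref{sec:key}
and~\ref{sec:entropy}. The proof of Theorem~\ref{thm:dense}, in Section~\ref{sec:dense}, is
independent of these.

\subsection{Discussion}

\subsubsection{Dimension theoretic consequences}

If $\Lambda$ is not a singleton, then it is infinite, so two compositions that agree on $\Lambda$
agree on $I$. If $\Lambda$ is a singleton, then $\Phi$ has exact overlaps by definition.

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
Suppose there are no exact overlaps. Then $h=H(\bp)$, and Theorem~\ref{thm:main} gives the equality
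for measures. For the set, put $s=s(\Phi)$ and apply this equality to $(f_u)_{u\in\Sigma_n}$ with
weights $q_u=\sup_I|f_u'|^s/Z_n$, where $Z_n$ normalises. Let
$\chi_n=-\sum_uq_u\log\sup_I|f_u'|$, which grows at least linearly in $n$. The entropy of the weights
is $s\chi_n+\log Z_n=s\chi_n+o(n)$. The Lyapunov exponent is $\chi_n+O(1)$ by bounded distortion.
Letting $n\to\infty$ gives $\dim_{\rm H}\Lambda\ge\min\{1,s\}$.

Conversely, suppose there is an exact overlap $f_u=f_v$. If $\Lambda$ is a singleton, then equality
clearly fails. Otherwise $f_{uv}=f_{vu}$ on $I$. Moreover $uv\ne vu$, since commuting words are powers
of one word and distinct powers of a contraction differ. Hence $h<H(\bp)$ for every $\bp$. Equality
fails for any $\bp$ close enough to a vertex of the simplex that $H(\bp)\le\chi$.
\end{proof}

Consider a family $(\Phi_t)$ depending analytically on a parameter $t$ in an interval, and suppose
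that one member has no exact overlaps. Each identity $f_{u,t}=f_{v,t}$ with $u\neq v$ then holds for
only a discrete set of $t$, and so does the existence of a common fixed point. Thus equality holds in
\eqref{eq:upper} outside a countable set of parameters. The exceptional set in
\cite[Corollary~1.4]{Rapaport} was known to have Hausdorff dimension zero.

\subsubsection{Concrete examples}

Let $P$ be a real polynomial of degree at least two, and let $t_1,\dots,t_N$ be distinct reals with
$\Phi=(P+t_i)_{i\in\cI}\in\mathfrak S_N$. Then equality holds in \eqref{eq:upper}, with no exceptional
values of the $t_i$. Indeed, the maps have distinct fixed points, and by comparing degrees any exact
overlap involves words of equal length. Suppose $P\circ F+t_i=P\circ G+t_j$, where $F,G$ are
compositions of equal length. They have the same degree and leading coefficient. Hence
$P\circ F-P\circ G$ is $F-G$ times a non-constant polynomial, which forces $F=G$ and $i=j$. By
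induction there are no exact overlaps. The criterion \cite[Proposition~1.8]{BKT} does not apply here,
because all the maps have the same pre-Schwarzian derivative.

\subsubsection{The role of non-linearity}

We outline the proof of Theorem~\ref{thm:main}. Suppose $\dim\mu_\bp<\min\{1,h/\chi\}$. Entropy
estimates produce two long random words that share long stretches, differ in many of the short blocks
between these stretches, and give almost the same map. At each time, the two partial compositions
differ by a map $\zeta$ near the identity. Along a shared stretch $w$, this map is conjugated by
$f_w$. It is determined by the past of the two words and, by analytic continuation, essentially also
by their future. The short blocks carry little entropy, so $w$ is almost independent of $\zeta$ both
before and after the conjugation. This is possible for similarities, which merely rescale a
translation. Proposition~\ref{prop:key} shows that it is impossible unless $\Phi$ is conjugate to a
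self-similar system.

\section{The key idea: conjugation of discrepancies}\label{sec:key}

Until the end of Section~\ref{sec:proof} we fix $\bp$ and $\Phi\in\mathfrak S_N$ whose attractor is not
a singleton. The letter $C$ denotes constants, depending on $\Phi$, whose value may change.

\subsection{Basic definitions and properties}

Let $U_\rho$ be the open $\rho$-neighbourhood of $I$ in $\bbC$. Choose $r>0$ so small that every $f_i$
is holomorphic and injective near $\overline{U_{3r}}$, and satisfies
$0<c_{\min}\le|f_i'|\le c_{\max}<1$ there. Then $f_i(U_\rho)\subseteq U_{c_{\max}\rho}$ for
$\rho\le3r$. Put $U=U_r$ and $\ell(u)=\lfloor-\log|f_u'(0)|\rfloor$. Bounded distortion and Cauchy's
estimate give, on $U_{2r}$,
\begin{equation}\label{eq:bd}
 C^{-1}2^{-\ell(u)}\le|f_u'|\le C2^{-\ell(u)},\qquad |f_u''|\le C2^{-\ell(u)},\qquad
 |\ell(uv)-\ell(u)-\ell(v)|\le C.
\end{equation}

For $\eps\le r$, let $\cN(\eps)$ be the set of holomorphic maps $\zeta\colon U\to\bbC$ with
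$\sup_U|\zeta-\id|\le\eps$. It is compact and metrisable for locally uniform convergence. For a word
$w$ and $\zeta^\pm\in\cN(r)$, write
\[
 \zeta^-\xrightarrow{w}\zeta^+\qquad\text{if}\qquad\zeta^-\circ f_w=f_w\circ\zeta^+\text{ on }U.
\]
This is a closed relation. Given $w$, each of $\zeta^-,\zeta^+$ determines the other, by the
injectivity of $f_w$ and the identity theorem. In particular, $\zeta^-=\id$ if and only if
$\zeta^+=\id$.

\begin{lemma}\label{lem:koebe}
The following hold for all sufficiently small $\eps>0$ and all words $u,v$.
\begin{enumerate}[label=(\alph*)]
\item If $g$ is holomorphic on $U$ and $|g-f_u|\le\eps2^{-\ell(u)}$, then $g=f_u\circ\zeta$ for a unique
$\zeta\in\cN(C\eps)$.
\item If $\zeta^\pm\in\cN(\eps)$ and $\zeta^-\xrightarrow{uv}\zeta^+$, then
$\zeta^-\xrightarrow{u}\zeta\xrightarrow{v}\zeta^+$ for some $\zeta\in\cN(C\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
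By Koebe's one-quarter theorem and \eqref{eq:bd}, the image under $f_u$ of the disc $B(z,C\eps)$
contains $g(z)$ for every $z\in U$. This proves (a).

For (b), we may assume that $u$ is non-empty. At the point $f_{uv}(0)\in f_u(U)$ we have
\[
 |\zeta^--\id|=|f_{uv}(\zeta^+(0))-f_{uv}(0)|\le C\eps2^{-\ell(u)}.
\]
The derivative of $\zeta^--\id$ is at most $C\eps$ on the convex set $U_{c_{\max}r}$. This set contains
$f_u(U)$, which has diameter at most $C2^{-\ell(u)}$. Hence
$|\zeta^-\circ f_u-f_u|\le C\eps2^{-\ell(u)}$ on $U$, and (a) gives $\zeta$ with
$\zeta^-\xrightarrow{u}\zeta$. The second relation follows from the injectivity of $f_u$.
\end{proof}

\begin{definition}
A map $\gamma\in\cN(r)$ is a \emph{discrepancy} if $f_u=f_v\circ\gamma$ on $U$ for some words $u,v$ of
equal length. Let $\cG(\eps)$ be the set of discrepancies in $\cN(\eps)$. We call $\Phi$
\emph{discrete} if $\cG(\eps)=\{\id\}$ for some $\eps>0$.
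\end{definition}

Let $x_1$ be the fixed point of $f_1$ and $\lambda=f_1'(x_1)$. The Koenigs map
$\varphi=\lim_n\lambda^{-n}(f_1^n-x_1)$ is holomorphic and injective on $U_{3r}$, and real on the real
line. Put $g_u=\varphi\circ f_u\circ\varphi^{-1}$, so that $g_1(z)=\lambda z$. We call $\Phi$
\emph{linear} if all $g_i$ are affine, and \emph{projective} if all $g_i$ are M\"obius maps but not all
are affine. The aim of this section is the following inequality.

\begin{proposition}\label{prop:key}
Suppose that $\Phi$ is not linear. There are $\eps_0,\kappa>0$ and $m\ge1$ with the following property.
Let $q\ge1$, let $w\in\Sigma_{qm}$ have law $\bp^{qm}$, and let $\zeta^\pm$ be random elements of the
closure of $\cG(\eps_0)$ such that $\zeta^-\xrightarrow{w}\zeta^+$ almost surely. Then
\[
 \MI(w;\zeta^-)+\MI(w;\zeta^+)\ge\kappa q\,\bbP(\zeta^-\ne\id).
\]
\end{proposition}

We prove it by excluding almost invariant measures for conjugation, which is analogous to the failure
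of inner amenability for a group \cite{Effros}.

\begin{definition}
A pair $(\alpha,\beta)$ of Borel probability measures on $\cN(r)\setminus\{\id\}$ is
\emph{$(m,\eta)$-invariant} if, for every $v\in\Sigma_m$, there is a coupling $(\zeta^-,\zeta^+)$ of
$\alpha$ and $\beta$ with $\bbP(\zeta^-\xrightarrow{v}\zeta^+)\ge1-\eta$.
\end{definition}

In the next two subsections we conjugate all maps by $\varphi$, keeping their names, and work on
$\Omega=\varphi(U)$. Since $\varphi$ is bi-Lipschitz on $U_{2r}$, distances to the identity change by
at most a bounded factor.

\subsection{Projective systems}

\begin{lemma}\label{lem:proj}
If $\Phi$ is projective, then for some $m$ there is no $(m,1/4)$-invariant pair carried by M\"obius
maps.
\end{lemma}

\begin{proof}
Let $D$ be the closed disc with diameter $\varphi([-r,1+r])$, and let $D^*$ be the closure of its
complement in the Riemann sphere. Each $g_i$ maps $D$ into its interior, and each $g_i^{-1}$ maps $D^*$
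into its interior. By the Schwarz lemma we obtain two contracting systems. The attractor of the first
is $\varphi(\Lambda)$. The attractor of the second contains $\infty$, and it is not a singleton because
some $g_i$ is not affine. So both attractors are infinite.

Therefore we can choose words $u_1,u_2,u_3,v_1,v_2,v_3$ of a common length $m/2$ such that the discs
$A_i=g_{u_i}(D)$ are pairwise disjoint, and so are the discs $B_i=g_{v_i}^{-1}(D^*)$. The map
$g_{u_iv_i}^{-1}$ sends the complement of $A_i$ into $B_i$.

Suppose $(\alpha,\beta)$ is a pair as in the statement. A M\"obius map other than the identity has one
or two fixed points on the sphere. Let $\bar\alpha$ be the law of a uniformly chosen fixed point of a
sample from $\alpha$, and define $\bar\beta$ likewise. If $\zeta^-\xrightarrow{v}\zeta^+$, then
$g_v^{-1}$ maps the fixed points of $\zeta^-$ onto those of $\zeta^+$. Hence
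$\bar\beta(B_i)\ge1-\bar\alpha(A_i)-1/4$. Summing over $i$ gives $1\ge3-1-3/4$, which is false.
\end{proof}

\subsection{Systems that are neither linear nor projective}

Throughout this subsection, assume that $\Phi$ is not linear, not projective, and not discrete. We
first approximate flows by discrepancies. This technique comes from the theory of non-discrete
pseudogroups, see Nakai \cite{Nakai} and Rebelo \cite{Rebelo}.

A \emph{chain} on a compact set $L\subset\Omega$ is a composition
$\gamma_1\circ\dots\circ\gamma_q$ of discrepancies such that every
$\gamma_l\circ\dots\circ\gamma_q$ maps $L$ into $\Omega$. We identify the vector field
$\xi(z)\partial_z$ with the function $\xi$, and write $g^*\xi=(\xi\circ g)/g'$.

\begin{lemma}\label{lem:flow}
Let $\xi$ be a real polynomial and $L\subset\Omega$ compact. If the flow of $\xi$ keeps $L$ in $\Omega$
between times $0$ and $t$, then the time-$t$ map $e^{t\xi}$ is a uniform limit of chains on $L$.
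\end{lemma}

\begin{proof}
Let $\mathcal V$ be the set of locally uniform limits on $\Omega$ of sequences $(\gamma_n-\id)/t_n$,
where $t_n\downarrow0$ and the $\gamma_n$ are discrepancies tending uniformly to $\id$. These limits
are real on the real line. By Lemma~\ref{lem:koebe}(a), the inverse of a discrepancy close to $\id$,
and its conjugate by $g_i$, are again discrepancies close to $\id$. So $\mathcal V$ is invariant under
$\xi\mapsto-\xi$ and under each $g_i^*$. Let $\fg$ be the closure, for locally uniform convergence, of
the real Lie algebra generated by $\mathcal V$. It is also invariant under each $g_i^*$.

The conclusion of the lemma holds for $\xi\in\mathcal V$, because
$\gamma_n^{\lfloor t/t_n\rfloor}\to e^{t\xi}$ for $t>0$ by Euler's method. It passes to scalar
multiples. It passes to sums and brackets by the Lie--Trotter product and commutator formulas, and to
limits by continuous dependence of flows on the field. Thus it holds for all $\xi\in\fg$. It remains
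to show that $\fg$ contains every monomial.

We first show that $\mathcal V\ne\{0\}$. For a discrepancy $\gamma\ne\id$, put
\[
 \gamma^{(j)}(z)=\lambda^{-j}\gamma(\lambda^jz),\qquad n_j=\sup_\Omega|\gamma^{(j)}-\id|.
\]
If $n_j$ is small, then $\gamma^{(j)}$ is a discrepancy: append $j$ letters $1$ to both words. Let $k$
be the order of vanishing of $\gamma-\id$ at $0$. If $k\ge2$ for some $\gamma$, then
$(\gamma^{(j)}-\id)/\lambda^{j(k-1)}$ tends to a non-zero multiple of $z^k$, and we are done.

Otherwise, for every $\gamma\ne\id$ we have $n_{j+1}/n_j\to|\lambda|^{k-1}\ge1$. Take the first $j$
with $n_{j+1}\ge|\lambda|n_j$, so that $n_j\le n_0$. The function $(\gamma^{(j+1)}-\id)/n_j$ is
bounded by $1/|\lambda|$ on $\lambda^{-1}\Omega\supset\overline\Omega$, and its supremum on $\Omega$ is
at least $|\lambda|$. Since $\Phi$ is not discrete, we can let $\gamma\to\id$. Montel's theorem then
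gives a non-zero element of $\mathcal V$.

Let $E=\{k\ge0:z^k\in\fg\}$. Suppose that the $k$th Taylor coefficient at $0$ of some $\xi\in\fg$ is
non-zero. As $g_1^*z^j=\lambda^{j-1}z^j$, the field $\xi_1=\prod_{j<k}(g_1^*-\lambda^{j-1})\xi$
vanishes to order exactly $k$. Then $\lambda^{-n(k-1)}(g_1^*)^n\xi_1$ tends to a non-zero multiple of
$z^k$, so $k\in E$.

A non-zero $\xi\in\fg$ cannot vanish at all points $g_u(0)$, because they are dense in the infinite
compact set $\varphi(\Lambda)$. So some $g_u^*\xi$ is non-zero at $0$, and $0\in E$. Now
$[1,z^k]=kz^{k-1}$ and $[z^2,z^k]=(k-2)z^{k+1}$. Hence either $E$ contains all $k\ge0$, or $\fg$ is the
space of real polynomials of degree at most $e$ for some $e\in\{0,1,2\}$.

In the second case, $g_i^*z^j=(g_i)^j/g_i'$ is a polynomial of degree at most $e$ for $0\le j\le e$,
where $(g_i)^j$ is the $j$th power. If $e=0$, then $g_i$ is affine. If $e\ge1$, then taking quotients
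shows that $g_i$ is rational and that $(g_i)^e$ has degree at most $e$. Either way every $g_i$ is a
M\"obius map, contrary to our assumption.
\end{proof}

Off the real line, these flows can rearrange discs freely. This gives a ping-pong configuration.

\begin{lemma}\label{lem:pingpong}
There are pairwise disjoint closed discs $D_1,D_2,D_3\subset\Omega$, with union $D$, such that the
following holds for each $i$. There are a compact set $E_i\subset D_i$ and a chain $a_i$ on
$L_i=E_i\cup(D\setminus D_i)$, injective on a neighbourhood of $L_i$, with
\[
 a_i(D\setminus D_i)\subseteq D_i\qquad\text{and}\qquad a_i(E_i)\supseteq D\setminus D_i .
\]
\end{lemma}

\begin{proof}
Fix an open disc $B$ with closure in $\Omega\cap\{\operatorname{Im}z>0\}$, and three disjoint closed
discs $D_i\subset B$. Let $E_i$ be a union of two disjoint closed discs in the interior of $D_i$. Let
$L$ be the union of slight enlargements of the four discs forming $L_i$.

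Choose an injective map $\phi\colon L\to B$ of the form $z\mapsto bz+b'$, $b>0$, on each disc, with two
properties. It sends the two discs of $D\setminus D_i$ into the interior of $D_i$. It sends the two
discs of $E_i$ onto discs containing those of $D\setminus D_i$ in their interiors.

We can obtain $\phi$ in finitely many stages. Shrink the four discs about their centres, translate
them one at a time in small steps to the required centres, and expand them. Each stage is the flow of
a field that is affine on each of four disjoint closed discs in $B$, whose interiors contain the
motion. Extend this field to the complex conjugate discs by reflection. The eight discs have connected
complement, so by Runge's theorem the field is a uniform limit on them of polynomials. By symmetry the
polynomials can be taken real.

Lemma~\ref{lem:flow} now shows that $\phi$ is a uniform limit of chains on $L$. By Cauchy's estimate
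and Rouch\'e's theorem, any sufficiently good approximation has the required properties.
\end{proof}

\begin{lemma}\label{lem:nonproj}
There are $m\ge1$ and $\eps,\eta>0$ such that no $(m,\eta)$-invariant pair is carried by $\cN(\eps)$.
\end{lemma}

\begin{proof}
Let the chains $a_i$ of Lemma~\ref{lem:pingpong} have length at most $q$. Each discrepancy $\gamma$
occurring in them satisfies $g_u=g_v\circ\gamma$ for some $u,v$ of equal length. By adding a common
prefix to $u$ and $v$, we may assume that all these words have the same length $m$. Suppose that
$(\alpha,\beta)$ is $(m,\eta)$-invariant and carried by $\cN(\eps)$, where $\eps$ and $\eta$ are small.

Fix one such $\gamma$, and glue the couplings for $v$ and $u$ along their common marginal $\alpha$. We
obtain a coupling $(\zeta,\tilde\zeta)$ of $\beta$ with itself such that, with probability at least
$1-2\eta$, some $\zeta^-$ satisfies $\zeta^-\xrightarrow{v}\zeta$ and
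$\zeta^-\xrightarrow{u}\tilde\zeta$. On this event,
\[
 g_v\circ\gamma\circ\tilde\zeta=g_u\circ\tilde\zeta=\zeta^-\circ g_u
 =\zeta^-\circ g_v\circ\gamma=g_v\circ\zeta\circ\gamma .
\]
Thus $\gamma\circ\tilde\zeta=\zeta\circ\gamma$ at every $z\in\Omega$ with
$\gamma(z),\tilde\zeta(z)\in\Omega$. The partial compositions of $a_i$ map $L_i$ into a compact subset
of $\Omega$. So, for small $\eps$, gluing along the chain gives a coupling $(\zeta,\tilde\zeta)$ of
$\beta$ with itself such that
\begin{equation}\label{eq:conj}
 a_i\circ\tilde\zeta=\zeta\circ a_i\quad\text{on }L_i
\end{equation}
with probability at least $1-2q\eta$.

To each $\zeta\ne\id$ we attach a finite non-zero measure $\fm_\zeta$ on $D$. If $\zeta$ has fixed
points in $D$, then $\fm_\zeta$ is the counting measure on them. Otherwise $\fm_\zeta$ has density
$|\zeta(z)-z|^{-2}$ with respect to area. Put $x_i(\zeta)=\fm_\zeta(D_i)/\fm_\zeta(D)$. We claim that
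\eqref{eq:conj} implies
\begin{equation}\label{eq:pp}
 x_i(\zeta)+x_i(\tilde\zeta)\ge3/4 .
\end{equation}

By \eqref{eq:conj} and the injectivity of $a_i$ near $L_i$, for $z\in L_i$ we have
\begin{equation}\label{eq:disp}
 |\zeta(a_i(z))-a_i(z)|=(1+O(\eps))\,|a_i'(z)|\,|\tilde\zeta(z)-z| .
\end{equation}
In particular, $z$ is fixed by $\tilde\zeta$ exactly when $a_i(z)$ is fixed by $\zeta$. Suppose that
exactly one of $\zeta,\tilde\zeta$ has fixed points in $D$. By Lemma~\ref{lem:pingpong} they all lie in
$D_i$, so \eqref{eq:pp} holds.

Otherwise the two measures are of the same kind. Then \eqref{eq:disp} and a change of variables give,
with $\theta=1+O(\eps)\ge1$,
\[
 \fm_{\tilde\zeta}(D_i)\ge\theta^{-1}\fm_\zeta(D\setminus D_i),\qquad
 \fm_{\tilde\zeta}(D\setminus D_i)\le\theta\,\fm_\zeta(D_i).
\]
Hence $x_i(\tilde\zeta)\ge\theta^{-2}(1-x_i(\zeta))$. This gives \eqref{eq:pp} once $\theta^2\le4/3$.

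Taking expectations in \eqref{eq:pp} yields $2\int x_i\,d\beta\ge\frac34(1-2q\eta)$. Summing over $i$
gives $2\ge\frac94(1-2q\eta)$, which is false for small $\eta$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

If $\Phi$ is discrete, choose $\eps_0$ with $\cG(\eps_0)=\{\id\}$; there is then nothing to prove.
Otherwise take $m,\eta,\eps$ from Lemma~\ref{lem:proj} or Lemma~\ref{lem:nonproj}, with any small $\eps$
in the projective case. Choose $\eps_0$ so that Lemma~\ref{lem:koebe}(b) applies to $\cN(\eps_0)$ and
produces maps in $\cN(\eps)$. Write $w=v_1\dots v_q$ with $v_i\in\Sigma_m$. Then there are
$\zeta_i\in\cN(\eps)$ with
\[
 \zeta^-=\zeta_0\xrightarrow{v_1}\zeta_1\xrightarrow{v_2}\cdots\xrightarrow{v_q}\zeta_q=\zeta^+ .
\]
In the projective case all $\zeta_i$ are M\"obius in the coordinate $\varphi$. Indeed, this holds for
discrepancies, and it passes to non-constant limits and to conjugates.

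The map $\zeta_{i-1}$ is a function of $(\zeta^-,v_1,\dots,v_{i-1})$, and $\zeta_i$ is a function of
$(\zeta^+,v_{i+1},\dots,v_q)$. As the $v_i$ are independent, the chain rule gives
\[
 \sum_{i=1}^q\MI(v_i;\zeta_{i-1})\le\MI(w;\zeta^-),\qquad\sum_{i=1}^q\MI(v_i;\zeta_i)\le\MI(w;\zeta^+).
\]
The event $A=\{\zeta_i\ne\id\}$ does not depend on $i$. It therefore suffices to find $\kappa>0$ such
that $\MI(v_i;\zeta_{i-1})+\MI(v_i;\zeta_i)\ge\kappa\bbP(A)$ for each $i$.

Suppose this fails, and let $\alpha,\beta$ be the laws of $\zeta_{i-1},\zeta_i$ given $A$. The
information $\MI(v_i;\zeta_i)$ is the expected relative entropy, with respect to $\bp^m$, of the law of
$v_i$ given $\zeta_i$. Since $A$ is determined by $\zeta_i$, the same expectation conditioned on $A$ is
less than $\kappa$. By Pinsker's inequality, the law of $(v_i,\zeta_i)$ given $A$ is within
$\sqrt\kappa$ of $\bp^m\times\beta$ in total variation. In the same way, the law of $(v_i,\zeta_{i-1})$
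given $A$ is within $\sqrt\kappa$ of $\bp^m\times\alpha$.

Take $\kappa$ small in terms of $\eta$, $m$ and $\bp$. Then, for every $v\in\Sigma_m$, the laws of
$\zeta_{i-1}$ and $\zeta_i$ given $A\cap\{v_i=v\}$ are within $\eta/2$ of $\alpha$ and $\beta$. On this
event $\zeta_{i-1}\xrightarrow{v}\zeta_i$. Gluing with maximal couplings shows that $(\alpha,\beta)$ is
$(m,\eta)$-invariant, a contradiction. \qed

\section{Entropy below the scale of a cylinder}\label{sec:entropy}

Write $\mu=\mu_\bp$ and $d=\dim\mu$. The measure $\mu$ has no atoms, since $\Lambda$ is not a singleton.
Let $\cD_n$ be the dyadic partition of level $n$, and let $[x]_n$ be its cell containing $x$. Exact
dimensionality gives $H(\mu,\cD_n)=dn+o(n)$. We repeatedly use the following fact: if $Y$ has at most
$M(Z)$ possible values given $Z$, then $H(Y\mid Z)\le\bbE\log M(Z)$.

Let $X=\lim_nW_n(0)$, and let $X_t$ be the corresponding point for $\sigma^t\omega$. Thus
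$X=W_t(X_t)$, where $X_t$ has law $\mu$ and is independent of $W_t$. Put
$\ell_t=\ell(\omega_1\dots\omega_t)$. By \eqref{eq:bd} and the ergodic theorem, as $n\to\infty$,
\begin{equation}\label{eq:lln}
 \bbE|\ell_{t+n}-\ell_t-\chi n|=o(n),\qquad H(\ell_{t+n}-\ell_t)=O(\log n),
\end{equation}
uniformly in $t\ge0$. Define
\[
 \Delta(t,K)=H\big([X]_{\ell_t+K}\,\big|\,[X]_{\ell_t},\ell_t\big),\qquad
 \Gamma(t,K)=H\big([X]_{\ell_t+K}\,\big|\,[X]_{\ell_t},\ell_t,X_t\big).
\]

\begin{lemma}\label{lem:Delta}
We have $\Delta(t,K)\le dK+o(K)$ as $K\to\infty$, uniformly in $t$.
\end{lemma}

\begin{proof}
Let $t'\ge t$. In $\Delta(t',K)$, condition further on $v=\omega_1\dots\omega_{t'-t}$ and on
$\ell'=\ell(\omega_{t'-t+1}\dots\omega_{t'})$. This can only decrease the entropy. Given $v$ and
$\ell'$, the cells $[X]_{\ell_{t'}+j}$ and $[X_{t'-t}]_{\ell'+j}$ determine each other up to boundedly
many choices, and $\ell_{t'}$ takes boundedly many values. The pair $(X_{t'-t},\ell')$ is independent
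of $v$ and has the law of $(X,\ell_t)$. Hence
\begin{equation}\label{eq:mono}
 \Delta(t',K)\ge\Delta(t,K)-C .
\end{equation}

Put $n=\lceil K/\chi\rceil$ and $e_i=H([X]_{\ell_{in}},\ell_{in})$. Let $D=\ell_{(i+1)n}-\ell_{in}$.
Given $D$, $\ell_{(i+1)n}$ and $[X]_{\ell_{(i+1)n}}$, there are at most $2^{|K-D|}$ choices for the
pair $([X]_{\ell_{in}+K},\ell_{in})$. So \eqref{eq:lln} gives
\[
 e_i+\Delta(in,K)\le e_{i+1}+o(K),
\]
uniformly in $i$. Comparing $\ell_{in}$ with $\chi in$ in the same way gives $e_i\le d\chi in+o(i)$ for
fixed $n$. Summing over $i$, we get $\liminf_i\Delta(in,K)\le dK+o(K)$. Now apply \eqref{eq:mono}.
\end{proof}

We need Rapaport's entropy increase theorem, which rests on Hochman's inverse theorem
\cite{Hochman} and assumes no separation. We state only the case of polynomials of degree one.
Identify $z\mapsto a+bz$ with $(a,b)\in\bbR^2$. For a law $\nu$ on such maps, let $\nu.\psi\mu$ be the
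law of $P(\psi(Y))$, where $P\sim\nu$ and $Y\sim\mu$ are independent.

\begin{theorem}[{\cite[Theorem~3.1]{Rapaport}}]\label{thm:rap}
Suppose $d<1$. For every $0<\eps<1$ there is $\rho>0$ such that the following holds for all large $M$.
Let $\nu$ be supported on maps $a+bz$ with $(a^2+b^2)^{1/2}\le1/\eps$ and $|b|\ge\eps$. Let
$\psi\in\mathcal C^1(I,I)$ satisfy $\eps\le|\psi'|\le1/\eps$. If $H(\nu,\cD_M)\ge\eps M$, then
$H(\nu.\psi\mu,\cD_M)\ge(d+\rho)M$.
\end{theorem}

The next proposition is a uniform version of the multiscale argument in \cite{Hochman,Rapaport}.

\begin{proposition}\label{prop:Gamma}
If $d<1$, then $\Gamma(t,K)=o(K)$ as $K\to\infty$, uniformly in $t$.
\end{proposition}

\begin{proof}
Fix a small $\eps>0$, take $\rho$ from Theorem~\ref{thm:rap}, and fix a large $M$. For $j\ge0$ write
$\ell=\ell_t+jM$ and
\[
 \Delta_j=H([X]_{\ell+M}\mid[X]_\ell,\ell_t),\qquad\Gamma_j=H([X]_{\ell+M}\mid[X]_\ell,\ell_t,X_t).
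\]
Let $j\ge1$, and let $w$ be the shortest prefix of $\sigma^t\omega$ with $\ell(w)\ge jM$. Then
$X_t=f_w(Y)$, where $Y$ has law $\mu$ and is independent of $(W_t,w)$. Write $f_w(I)=[a,a+b]$ and
$\psi=(f_w-a)/b$. Let $\cF=(\ell_t,w,[W_t(a)]_\ell)$, and let $e$ be the left endpoint of
$[W_t(a)]_\ell$. Let $\nu$ be the law, given $\cF$, of the affine map
\[
 P(z)=2^\ell\big(W_t(a)-e+W_t'(a)\,bz\big).
\]
By \eqref{eq:bd}, both $2^{jM}b$ and $|P'|$ lie in $[C^{-1},C]$. So $\nu$ and $\psi$ satisfy the bounds
in Theorem~\ref{thm:rap} when $\eps$ is small. Taylor's theorem gives
\begin{equation}\label{eq:taylor}
 |2^\ell(X-e)-P(\psi(Y))|\le C2^{\ell-\ell_t}b^2\le C2^{-M}.
\end{equation}

Given $\cF$, the cell $[X]_\ell$ has boundedly many values. Conditioning on $\cF$ and using
\eqref{eq:taylor} therefore gives
\[
 \Delta_j\ge\bbE\,H(\nu.\psi\mu,\cD_M)-C .
\]
Since $(w,Y)$ is independent of $W_t$, we may replace $X_t$ by $(w,Y)$ in the definition of $\Gamma_j$.
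Given $([X]_\ell,\ell_t,w,Y)$, the variable $\cF$ has boundedly many values. Given $\cF$, $Y$ and the
level-$M$ cell of $P$, so does $[X]_{\ell+M}$, by \eqref{eq:taylor}. Hence
\[
 \Gamma_j\le\bbE\,H(\nu,\cD_M)+C .
\]

For large $M$ we always have $H(\nu,\cD_M)\le3M$. By concavity of entropy we also have
$H(\nu.\psi\mu,\cD_M)\ge H(\mu,\cD_M)-C\ge(d-\eps\rho)M$. Together with Theorem~\ref{thm:rap}, this
gives
\[
 H(\nu,\cD_M)\le\eps M+\frac3\rho\big(H(\nu.\psi\mu,\cD_M)-(d-\eps\rho)M\big).
\]
Thus $\Gamma_j\le5\eps M+\frac3\rho(\Delta_j-dM)$ for all $j\ge1$, if $M$ is large. Sum over $1\le j<q$
and use $\Gamma_0\le M$ and $\Delta_0\ge0$. We obtain
\[
 \Gamma(t,qM)\le M+5\eps qM+\frac3\rho\big(\Delta(t,qM)-d(q-1)M\big).
\]
Since $\Gamma(t,K)$ increases with $K$, Lemma~\ref{lem:Delta} gives
$\limsup_K\sup_t\Gamma(t,K)/K\le5\eps$.
\end{proof}

Now fix $\eps_0>0$. For a word $u$, let $e(u)$ be the left endpoint of $[f_u(0)]_{\ell(u)}$. The
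functions $2^{\ell(u)}(f_u-e(u))$ are uniformly bounded on $U_{2r}$. By Montel's theorem, they can be
divided into finitely many classes of arbitrarily small diameter in the supremum norm on $U$. The
\emph{type} of $f_u$ consists of $\ell(u)$, $e(u)$ and this class. By Lemma~\ref{lem:koebe}(a), we can
choose the classes so that, for words of equal length,
\begin{equation}\label{eq:type}
 f_u,f_v\text{ have the same type}\quad\Longrightarrow\quad
 f_u=f_v\circ\zeta\text{ for some }\zeta\in\cG(\eps_0).
\end{equation}
Let $\tau_t$ be the type of $W_t$. For any $y\in I$, the variables $\tau_t$ and
$(\ell_t,[W_t(y)]_{\ell_t})$ determine each other up to a number of choices bounded in terms of $\Phi$
and $\eps_0$, independently of $y$.

\begin{corollary}\label{cor:types}
Suppose $d<1$. As $n\to\infty$, uniformly in $t$,
\[
 H(\tau_{t+n}\mid\tau_t)\le d\chi n+o(n),\qquad
 H(\tau_{t+n}\mid\tau_t,\omega_{t+1},\dots,\omega_{t+n})=o(n).
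\]
\end{corollary}

\begin{proof}
Put $K=\lceil\chi n\rceil$ and $D=\ell_{t+n}-\ell_t$. Given $\ell_t$, $D$ and $[X]_{\ell_t+K}$, the type
$\tau_{t+n}$ has $O(2^{|D-K|})$ possible values. By \eqref{eq:lln}, the first entropy is at most
$\Delta(t,K)+o(n)$. The second is unchanged if we condition on all of $\sigma^t\omega$, which
determines $X_t$. So it is at most $\Gamma(t,K)+o(n)$. Apply Lemma~\ref{lem:Delta} and
Proposition~\ref{prop:Gamma}.
\end{proof}

\section{Proof of the dimension formula}\label{sec:proof}

For linear systems we use the following result.

\begin{theorem}[\cite{OpenAI,KK}]\label{thm:ss}
For every finite family of maps $x\mapsto\lambda_ix+t_i$ on $\bbR$ with $0<|\lambda_i|<1$, and every
positive probability vector, the self-similar measure has dimension $\min\{1,h/\chi\}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Conjugation by $\varphi$ preserves $d$, $h$ and $\chi$. So Theorem~\ref{thm:ss} covers the linear case,
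and we assume that $\Phi$ is not linear. By \eqref{eq:lln},
$H([X]_{\lfloor\chi n\rfloor})\le H(W_n)+o(n)$, and hence $d\le\min\{1,h/\chi\}$. Suppose for a
contradiction that
\[
 d<1\qquad\text{and}\qquad\delta:=h-d\chi>0 .
\]
Take $\eps_0,\kappa,m$ from Proposition~\ref{prop:key}, and define types using this $\eps_0$. Put
$\theta=\delta/(3\log N)$ and fix an integer
\begin{equation}\label{eq:A}
 A>\frac{12\log N}{\kappa\theta}.
\end{equation}
We next fix a large $n$, as specified in Step 1. The remaining parameters are $k\to\infty$ and
$J=J(k)$, which is taken sufficiently large for each $k$.

\medskip\noindent\emph{Step 1: two words with common stretches.}
Decompose the beginning of $\omega$ as
\[
 \omega_1\dots\omega_T=w_0u_1w_1u_2\dots u_Jw_J,\qquad|u_j|=n,\quad|w_j|=Anm .
\]
Let $y=(y_1,\dots,y_k)$ consist of independent samples from $\mu$, independent of $\omega$. Put
$K=\lceil(k+1)T\log(1/c_{\min})\rceil$. Let $Z$ consist of the following data:
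\begin{enumerate}[label=(\roman*)]
\item the words $w_0,\dots,w_J$ and the points $y$;
\item the types $\tau_t$ at the beginning and at the end of every $w_j$;
\item the cells $[W_T(y_i)]_{\ell_T+K}$ for $1\le i\le k$.
\end{enumerate}
Apply the first estimate of Corollary~\ref{cor:types} across each $u_j$, and the second across each
$w_j$. The entropy of (ii) given (i) is then at most
\[
 J(d\chi n+o(n))+(J+1)\,o(Anm).
\]
Fix $n\ge6/\delta$ so large that this is at most $J(d\chi+\delta/4)n$ for all $J\ge1$.

The entropy of (iii) given (i) and (ii) is at most $k(\Gamma(T,K)+O(1))$. By
Proposition~\ref{prop:Gamma} this is $o(J)$ for fixed $k$, so it is at most $J\delta n/4$ for large
$J$. The maps $f_{u_j}$ are independent of each other and of (i), and each has entropy at least $hn$.
Therefore
\begin{equation}\label{eq:hidden}
 \sum_{j=1}^JH(f_{u_j}\mid Z)\ge H(f_{u_1},\dots,f_{u_J}\mid Z)\ge J\delta n/2 .
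\end{equation}

Let $\tilde\omega$ be a conditionally independent copy of $\omega$ given $Z$, and mark the
corresponding objects with a tilde. Note that $\tilde w_j=w_j$. By Fano's inequality,
\[
 H(f_{u_j}\mid Z)\le H(f_{u_j}\mid f_{\tilde u_j})\le1+\bbP(f_{u_j}\ne f_{\tilde u_j})\,n\log N .
\]
Together with \eqref{eq:hidden}, this gives
\begin{equation}\label{eq:differ}
 \frac1J\sum_{j=1}^J\bbP(f_{u_j}\ne f_{\tilde u_j})\ge\theta .
\end{equation}

\medskip\noindent\emph{Step 2: the discrepancies.}
By \eqref{eq:type}, at the beginning and at the end of $w_j$ we can write
$W_t=\tilde W_t\circ\zeta$ with $\zeta\in\cG(\eps_0)$. Call these two discrepancies $\zeta_j^-$ and
$\zeta_j^+$. The injectivity of $\tilde W_t$ shows that they are real on $I$ and that
\[
 \zeta_j^-\xrightarrow{w_j}\zeta_j^+,\qquad\zeta_{j-1}^+\circ f_{u_j}=f_{\tilde u_j}\circ\zeta_j^- .
\]
The second identity implies
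\[
 \sup_I|f_{u_j}-f_{\tilde u_j}|\le\sup_I|\zeta_{j-1}^+-\id|+\sup_I|\zeta_j^--\id| .
\]
Let $2b>0$ be the least distance on $I$ between two distinct maps $f_u$ with $u\in\Sigma_n$. It does
not depend on $k$ or $J$. Let $E$ be the closed set of pairs in $\cN(\eps_0)^2$ in which at least one
map has distance at least $b$ from $\id$ on $I$. If $f_{u_j}\ne f_{\tilde u_j}$, then $E$ contains
$(\zeta_{j-1}^-,\zeta_{j-1}^+)$ or $(\zeta_j^-,\zeta_j^+)$. So, for $J\ge2$, \eqref{eq:differ} gives
\begin{equation}\label{eq:visible}
 \frac1{J+1}\sum_{j=0}^J\bbP\big((\zeta_j^-,\zeta_j^+)\in E\big)\ge\frac\theta3 .
\end{equation}

\medskip\noindent\emph{Step 3: information from the past and from the future.}
Let $\cM=(u_j,\tilde u_j)_{1\le j\le J}$, so that $H(\cM)\le2Jn\log N$. The map $\zeta_j^-$ is a
function of $\cM$ and $w_{<j}=(w_0,\dots,w_{j-1})$. Since the $w_j$ are independent,
\begin{equation}\label{eq:past}
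 \sum_{j=0}^J\MI(w_j;\zeta_j^-)\le\sum_{j=0}^J\MI(w_j;\cM\mid w_{<j})\le2Jn\log N .
\end{equation}
Let $\hat\zeta_j$ have the conditional law of $\zeta_j^+$ given $(\cM,w_{>j},y)$, and be conditionally
independent of everything else. Since $y$ is independent of the $w_j$, we similarly have
\begin{equation}\label{eq:future}
 \sum_{j=0}^J\MI(w_j;\hat\zeta_j)\le\sum_{j=0}^J\MI(w_j;\cM\mid w_{>j},y)\le2Jn\log N .
\end{equation}

We claim that $\hat\zeta_j-\zeta_j^+\to0$ in probability as $k\to\infty$, uniformly in $j$, provided
that $J(k)$ is large enough. Let $t$ be the time at which $w_j$ ends. Write $W_T=W_t\circ V$ and
$\tilde W_T=\tilde W_t\circ\tilde V$, where $V$ and $\tilde V$ are functions of $(\cM,w_{>j})$. By
(iii), the two points
\[
 \tilde W_t\big(\zeta_j^+(V(y_i))\big)=W_T(y_i)\qquad\text{and}\qquad
 \tilde W_t\big(\tilde V(y_i)\big)=\tilde W_T(y_i)
\]
are within $2^{-K}$ of each other. The mean value theorem gives
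\[
 |\zeta_j^+(V(y_i))-\tilde V(y_i)|\le c_{\min}^{-T}2^{-K}\le c_{\min}^{kT}.
\]
Apart from $\zeta_j^+$, this inequality involves only $(\cM,w_{>j},y)$. So it also holds almost surely
for $\hat\zeta_j$. Thus $\phi=\hat\zeta_j-\zeta_j^+$ has modulus at most $2c_{\min}^{kT}$ at the $k$
points $V(y_i)\in I$.

These points are $\varsigma c_{\min}^T$-separated, where $\varsigma=\min_{i\ne i'}|y_i-y_{i'}|$ is
almost surely positive. The Lagrange polynomial $Q$ interpolating $\phi$ at them therefore satisfies
\[
 \sup_U|Q|\le2k\,(\operatorname{diam}U/\varsigma)^{k-1}c_{\min}^T .
\]
For large $J(k)$, the right side is at most $1/k$ with probability at least $1-1/k$. On that event,
$\phi-Q$ is bounded on $U$ by $2\eps_0+1$ and has at least $k$ zeros in $I$. By the theorems of Montel
and Hurwitz, such functions tend to $0$ locally uniformly as $k\to\infty$. This proves the claim.

\medskip\noindent\emph{Step 4: passing to the limit.}
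Choose $j$ uniformly from $\{0,\dots,J\}$, independently of everything else. By compactness,
$(\zeta_j^-,w_j,\zeta_j^+)$ converges in law, along a subsequence of $k$, to a triple
$(\zeta^-,w,\zeta^+)$. The word $w$ has law $\bp^{Anm}$, the maps $\zeta^\pm$ lie in the closure of
$\cG(\eps_0)$, and $\zeta^-\xrightarrow{w}\zeta^+$ almost surely. Since $E$ is closed,
\eqref{eq:visible} gives $\bbP(\zeta^-\ne\id)\ge\theta/3$.

By Step 3, $(w_j,\hat\zeta_j)$ converges in law to $(w,\zeta^+)$. The law of $w_j$ does not depend on
$j$, so averaging over $j$ does not increase mutual information. Mutual information is also lower
semicontinuous under convergence in law. Hence \eqref{eq:past} and \eqref{eq:future} give
\[
 \MI(w;\zeta^-)+\MI(w;\zeta^+)\le4n\log N .
\]
Proposition~\ref{prop:key} with $q=An$ now yields $\kappa An\theta/3\le4n\log N$. This contradicts
\eqref{eq:A}.
\end{proof}

\section{Density of the SESC in the analytic topology}\label{sec:dense}

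We use a covering argument of transversality type. Related arguments, with perturbations near the
boundary, give $\mathcal C^2$-density in \cite{Kaenmaki}.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Choose a closed interval $J\subset(0,1)$ whose interior contains every $f_i(I)$. Choose distinct points
$x_1,\dots,x_k\in I\setminus J$, and let $\eps>0$ be small. By Weierstrass approximation and a small
Hermite correction, there are real polynomials with
\[
 \|P_l\|_{\mathcal C^2(J)}\le\eps,\qquad P_l(x_{l'})=P_l'(x_{l'})=0,\qquad P_l''(x_{l'})=\delta_{ll'} .
\]
Take $B$ so small that, for $t\in B$, the maps of $\Phi_t$ send $I$ into $J$, have derivatives of
modulus between $\frac12\min_{i}\inf_I|f_i'|$ and $c$, and are within $1$ of the $f_i$ in
$\mathcal C^3(I)$.

Let $H^t_\omega$ be the projection \eqref{eq:dual} for $\Phi_t$, and let $x\in J$. The orbit of $x$
stays in $J$. The derivative in $t_{i,l}$ of each point of the orbit is at most $\eps/(1-c)$. That of
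the $n$th term of \eqref{eq:dual} is therefore at most $C\eps nc^n$. Hence
\begin{equation}\label{eq:lip}
 |\partial_{t_{i,l}}H^t_\omega(x)|\le C\eps,\qquad|H^t_\omega(x)-H^t_{\omega'}(x)|\le Cc^n
\end{equation}
whenever $\omega$ and $\omega'$ share their first $n$ letters. Here $C$ depends only on $\Phi$ and $c$.

For $\omega_1=i$, the choice of the $P_l$ gives
\[
 H^t_\omega(x_l)=\frac{f_i''(x_l)+t_{i,l}}{f_i'(x_l)}+f_i'(x_l)\,H^t_{\sigma\omega}(f_i(x_l)).
\]
Suppose $H^t_\omega\equiv H^t_{\tilde\omega}$ with $\omega_1=i\ne j=\tilde\omega_1$. Evaluating at the
$x_l$, we get
\[
 t_{i,l}=\frac{f_i'(x_l)}{f_j'(x_l)}\,t_{j,l}+R_l(t,\omega,\tilde\omega),\qquad1\le l\le k .
\]
By \eqref{eq:lip}, if $\eps$ is small in terms of $\Phi$, $c$ and $k$, then $R_l$ is $\frac12$-Lipschitz
in $t$ for the maximum norm. It changes by at most $Cc^n$ when $\omega,\tilde\omega$ are altered after
their $n$th letters.

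Consequently, the first $n$ letters of $\omega$ and $\tilde\omega$, together with the $(N-1)k$
coordinates $t_{i',l}$, $i'\ne i$, known to within $c^n$, determine $t$ to within $Cc^n$. The set
$\{t\in B:\Phi_t\notin\mathfrak D_N\}$ is thus covered by $O(N^{2n}c^{-n(N-1)k})$ cubes of side $Cc^n$.
This is the required bound.

For the last assertion, first replace $f_i$ by $(1-s)f_i+s/2$ with $s>0$ small, so that
$f_i(I)\subset(0,1)$. For $k>2\log N/\log(1/c)$ the exceptional set has Lebesgue measure zero. So
$\Phi_t\in\mathfrak D_N$ for some arbitrarily small $t$, while the polynomials $P_l$ stay fixed.
\end{proof}

\end{document}
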